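\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{On rational functions sharing a Fatou component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ and $B$ be complex rational functions of degree at least two. We show that if one connected component of the Fatou set of $A$ is also a component of the Fatou set of $B$, then $A$ and $B$ have the same Julia set. Unless this set is a circle or an arc of a circle, they also have the same measure of maximal entropy. Nothing is assumed about the type or the topology of the component, or about the critical orbits. We also show that two rational functions with a common Siegel disk have a common iterate, without assuming that the two centers of the disk coincide.
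\end{abstract}

\maketitle

\section{Introduction}

The problem of describing rational functions with a common Julia set originates in the work of Fatou and Julia on commuting functions. For polynomials, it was solved by Baker and Eremenko \cite{BE}, Beardon \cite{Be}, and Schmidt and Steinmetz \cite{SS}. For rational functions, Levin \cite{Le} and Levin and Przytycki \cite{LP} related it to the measure of maximal entropy and to functional equations between iterates. Later, the hypothesis that the Julia sets coincide was relaxed in two ways. Dinh \cite{Di} and Pakovich \cite{P1} studied polynomials sharing preimages of compact sets, which led to a criterion for semiconjugacy in terms of Julia sets \cite{P2}, \cite{P3}. Dujardin, Favre, and Gauthier \cite{DFG} and Ji and Xie \cite{JX} studied local isomorphisms between Julia sets, under additional assumptions on measures, expansion, or topology.

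This paper concerns a third relaxation. Instead of the whole Fatou set, we are given just one of its connected components, and we ask whether the Julia set can be recovered from it. The closest result known to us is due to Saleh \cite[Corollary~1.7]{Sa}. He classified the rational functions that have the basin of infinity of a non-special polynomial as a periodic Fatou component, provided that the Julia set of the polynomial is disconnected or admits a non-degenerate locally connected model. Here a polynomial is called \emph{special} if it is conjugate to $z^d$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial.

The boundary of the basin of infinity is the whole Julia set of the polynomial. In general, however, the boundary of a Fatou component may be nowhere dense in the Julia set, as happens for the bounded components of $z^2-1$. A common component therefore provides no local isomorphism between Julia sets, and the results of \cite{Le}, \cite{LP}, \cite{DFG}, \cite{JX} do not apply to it.

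We write $J(A)$ for the Julia set of $A$ and $\mu_A$ for its measure of maximal entropy. Our main result answers the above question in all cases.

\begin{theorem}\label{t1}
Let $A$ and $B$ be rational functions of degree at least two that have a common Fatou component. Then $J(A)=J(B)$. If this set is neither a circle nor an arc of a circle, then $\mu_A=\mu_B$.
\end{theorem}

The component need not be periodic for either function, and it need not be known in advance to have the same type for both. The exception in the second assertion is necessary, as finite Blaschke products fixing the origin show. Outside this exception, it follows from \cite{Le}, \cite{LP} that some iterates $F$ and $G$ of $A$ and $B$ satisfy $F\circ F=F\circ G$ and $G\circ G=G\circ F$. Note that, even under the stronger hypothesis $J(A)=J(B)\ne\CP$, the equality of measures is obtained in \cite{LP} only in the absence of parabolic points and rotation domains.

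For rotation domains, the conclusion is stronger.

\begin{theorem}\label{t2}
Let $A$ and $B$ be rational functions of degree at least two, and let $U$ be a Siegel disk or a Herman ring for each of them. Then $A^{\circ k}=B^{\circ l}$ for some $k,l\ge1$. In particular, a Siegel disk, regarded as a subset of $\CP$, determines its center.
\end{theorem}

For Herman rings, and for Siegel disks with a common center, suitable iterates of $A$ and $B$ clearly commute, and Ritt's theorem \cite{Ri} applies. The new point is that two different centers are impossible. We recall the question about shared rotation domains being attributed to O.~Ivrii, but cannot give a reference.

We deduce Theorem~\ref{t1} from a statement about shared preimages.

\begin{theorem}\label{t3}
Let $V$ and $W$ be Fatou components of rational functions $A$ and $B$ of degree at least two, and let $X$ and $Y$ be non-constant rational functions. Assume that $X^{-1}(V)$ and $Y^{-1}(W)$ have a common connected component. Then either each of $J(A)$, $J(B)$ is a circle or an arc of a circle, or
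\begin{equation}\label{main}
\frac{X^*\mu_A}{\deg X}=\frac{Y^*\mu_B}{\deg Y},
\end{equation}
and hence $X^{-1}(J(A))=Y^{-1}(J(B))$.
\end{theorem}

For polynomials, this gives the following.

\begin{corollary}\label{c1}
Let $A$ and $B$ be polynomials of degree at least two, with $B$ non-special.
\begin{itemize}
\item[(a)] If $A$ and $B$ have a common Fatou component, then $A=\nu_1\circ Q^{\circ k}$ and $B=\nu_2\circ Q^{\circ l}$ for a polynomial $Q$, integers $k,l\ge 1$, and affine symmetries $\nu_1,\nu_2$ of $J(Q)$.
\item[(b)] If a polynomial $X$ maps some Fatou component of $B$ properly onto a Fatou component of $A$, then $\widehat A\circ X=X\circ B$ for a polynomial $\widehat A$ with $J(\widehat A)=J(A)$.
\end{itemize}
\end{corollary}

Our general scheme is the one introduced in \cite{Le}, \cite{LP} and developed in \cite{DFG}, \cite{JX}. One magnifies a local symmetry at infinitely many scales and shows that two of the magnifications coincide. Here it has to be carried out for maps that respect only one component, and only from one side. Most of the work goes into finding univalent magnifications in the presence of arbitrary critical orbits.

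The paper is arranged in the following way. In Section~2, we reduce \eqref{main} to the preperiodicity of a curve and prove a version of Levin's finiteness theorem for a single domain. Section~3 deals with infinitely connected components. In Section~4, we prove two distortion estimates, which are applied to simply connected basins in Section~5 and to rotation domains in Section~6. The results stated above are proved in Section~7.

\section{Measures and symmetries}

\subsection{Fatou components}\label{s21}
We use \cite{Mi} for the basic facts of complex dynamics. By Sullivan's theorem, every Fatou component is preperiodic. In Theorem~\ref{t3}, we may replace $X,Y$ by $A^{\circ k}\circ X$, $B^{\circ k}\circ Y$, and then replace $A,B$ by iterates. Thus, \emph{we assume from now on that $A(V)=V$, $B(W)=W$, and that $U$ is a component of both $X^{-1}(V)$ and $Y^{-1}(W)$}. The four maps
\begin{equation}\label{four}
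A\colon V\to V,\qquad B\colon W\to W,\qquad X\colon U\to V,\qquad Y\colon U\to W
\end{equation}
are proper. Hence, $U,V,W$ are either all finitely connected or all infinitely connected. Since Julia sets are perfect, their complements have no isolated points.

The component $V$ is a rotation domain or a \emph{basin}, by which we mean an immediate attracting, superattracting, or parabolic basin. A basin is simply or infinitely connected. If it is simply connected, a Riemann map $\psi$ conjugates $A|_V$ to a Blaschke product $P$ of degree at least two. In the (super)attracting case, we take $P(0)=0$. In the parabolic case, $P$ can be written on the upper half-plane as
\begin{equation}\label{boole}
P(y)=y-\sum_{i}\frac{c_i}{y-x_i},\qquad c_i>0,\quad x_i\in\R,
\end{equation}
and its iterates tend to $\infty$ there. Indeed, placing the Denjoy--Wolff point at $\infty$ gives this form with $ay+b$, $a\ge1$, in place of the first term. If $a>1$ or $b\neq0$, the hyperbolic distance between consecutive points of an orbit is bounded below, whereas in a parabolic basin it tends to zero. In both cases, $J(P)$ is the whole boundary circle.

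\subsection{Preperiodic curves}
For a non-constant holomorphic map $p$ between compact Riemann surfaces, set $p^\sharp\mu=p^*\mu/\deg p$. The measure $\mu_A$ has support $J(A)$, has continuous local potentials, and satisfies $A^\sharp\mu_A=\mu_A$.

\begin{lemma}\label{osc}
Let $p,q\colon R\to R'$ be non-constant holomorphic maps of different degrees between compact Riemann surfaces. Let $\mu,\nu$ be probability measures on $R'$ with continuous local potentials. If $p^\sharp\mu=q^\sharp\mu$ and $p^\sharp\nu=q^\sharp\nu$, then $\mu=\nu$.
\end{lemma}

\begin{proof}
Write $\mu-\nu=dd^cu$ with $u$ continuous. The function $(u\circ p)/\deg p-(u\circ q)/\deg q$ is harmonic, hence constant. Therefore,
\[
(\max u-\min u)/\deg p=(\max u-\min u)/\deg q,
\]
so $u$ is constant.
\end{proof}

An irreducible curve $Z\subset(\CP)^2$ will be called \emph{weakly $(A,B)$-preperiodic} if
\[
(A^{\circ a},B^{\circ b})(Z)=(A^{\circ a'},B^{\circ b'})(Z)
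\]
for some $a'>a\ge0$ and $b'>b\ge0$.

\begin{lemma}\label{curve}
Let $p,q\colon R\to\CP$ be non-constant holomorphic maps on a compact Riemann surface. If $(p,q)(R)$ is weakly $(A,B)$-preperiodic, then $p^\sharp\mu_A=q^\sharp\mu_B$.
\end{lemma}

\begin{proof}
Let $R'$ be the normalization of $(A^{\circ a}\circ p,B^{\circ b}\circ q)(R)$, with projections $\pi_1,\pi_2$. The map $(A^{\circ(a'-a)},B^{\circ(b'-b)})$ induces a map $F\colon R'\to R'$ of degree at least two. Both $\pi_1^\sharp\mu_A$ and $\pi_2^\sharp\mu_B$ are fixed by $F^\sharp$, so they are equal by Lemma~\ref{osc} applied to $F$ and $\id$. It remains to pull this equality back to $R$.
\end{proof}

\begin{lemma}\label{crit}
Let $\sigma$ be a holomorphic germ with $Y\circ\sigma=B\circ Y$. If the irreducible curve containing the points $(X(z),X(\sigma(z)))$ is weakly $(A,A)$-preperiodic, then \eqref{main} holds.
\end{lemma}

\begin{proof}
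Let $p,q$ be the projections of the normalized Zariski closure of the graph of $\sigma$. Then $Y\circ q=B\circ Y\circ p$. Thus, $\deg q>\deg p$, and $p^\sharp$, $q^\sharp$ agree on $Y^\sharp\mu_B$. By Lemma~\ref{curve}, they also agree on $X^\sharp\mu_A$. Now apply Lemma~\ref{osc}.
\end{proof}

\subsection{Free arcs}
We say that a domain $\Omega$ \emph{has a free arc} if some univalent map of the unit disk sends the upper half-disk into $\Omega$ and the real diameter into $\partial\Omega$. A free arc can be shrunk so as to avoid critical points and critical values. Hence, if one of $U,V,W$ has a free arc, then all three do.

The next lemma is essentially classical (cf.\ \cite{Fa}, \cite{Br}). Since our condition concerns only one side of the arc, we include a proof.

\begin{lemma}\label{free}
If $V$ is finitely connected and has a free arc, then $V$ is a basin, and $J(A)$ is a circle or an arc of a circle.
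\end{lemma}

\begin{proof}
Let $\psi$ map the unit disk or a round annulus conformally onto $V$, so that $\psi\circ P=A\circ\psi$, where $P$ is an irrational rotation or the Blaschke product of Section~\ref{s21}. By the reflection principle, $\psi$ extends meromorphically across an arc of a boundary circle. The images of this arc under the iterates of $P$ cover the circle, and $P$ has no critical points on it. Thus, the functional equation extends $\psi$ across the whole circle. If $P$ were a rotation, the iterates of $A$ would then be normal at points of $\partial V$. Hence, $V$ is a basin, and $\psi$ is meromorphic for $|z|<\rho$, where $\rho>1$.

On $\{|z|\ge\rho\}$, the iterates of $P$ converge uniformly to a point $o$, which is $\infty$ in the attracting case and lies on the unit circle in the parabolic case. Let $O$ be a small closed disk about $o$. For large $n$, all $P^{\circ n}$-preimages $z$ of a point $w\notin O$ satisfy $|z|<\rho$. The corresponding values $A^{\circ n}(\psi(z))$ all equal $\psi(w)$ when $|w|<1$. By analytic continuation, they agree with each other for every $w\notin O$. This extends $\psi$ meromorphically to $\CP\setminus\{o\}$.

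In the parabolic case, $\psi$ is already meromorphic at $o$, so it is rational. In the attracting case, we use a theorem of Eremenko (\cite[Theorem~2]{Er}, see also \cite[Section~2]{JX}): if a transcendental meromorphic function $\psi$ on $\C$ satisfies $\psi\circ P=A\circ\psi$ with $P,A$ rational and $\deg P\ge2$, then $A$ is a Latt\`es map. Since $A$ has a Fatou component, $\psi$ is rational in this case too.

It follows that $J(A)=\psi(J(P))$ is connected and has a non-empty relatively open part that is a smooth arc. A Julia set with the latter property lies in a circle (\cite{Fa}, \cite{ES}).
\end{proof}

\subsection{Symmetries of a domain}
Let $\Omega,\Omega'$, and $D$ be domains in $\CP$, and let $z\in D\cap\Omega$. A non-constant holomorphic map $\sigma\colon D\to\CP$ is called a \emph{symmetry from $\Omega$ to $\Omega'$ at $z$} if, for every path $c$ in $D$ starting at $z$,
\[
c\subset\Omega\iff\sigma(c)\subset\Omega'.
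\]
When $\Omega'=\Omega$, we speak of a \emph{symmetry of $\Omega$}. The following properties are immediate from the definition and will be used without comment.
\begin{itemize}
\item The point $z$ may be moved within its component of $D\cap\Omega$. Restrictions and compositions of symmetries are symmetries.
\item If $\sigma_1\circ\sigma=\sigma_2$, where $\sigma_1$ and $\sigma_2$ are symmetries to the same domain at $\sigma(z)$ and at $z$, then $\sigma$ is a symmetry at $z$.
\item The rational functions in \eqref{four} are symmetries at all points of the indicated domains.
\end{itemize}

Let $D\not\subset\Omega$ be a Jordan domain, and let $z\in D\cap\Omega$. A \emph{contraction of $(D,z)$} is a univalent symmetry $\kappa$ of $\Omega$ at $z$, defined on $D$, such that $\kappa(D)\Subset D$ and the points $z,\kappa(z)$ lie in the same component of $D\cap\Omega$. Its iterates are symmetries, and they converge uniformly to a fixed point $p$. We have $p\notin\Omega$, for otherwise $\kappa^{\circ n}(D)\subset\Omega$ for large $n$, and so $D\subset\Omega$.

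The following theorem and its proof adapt Levin's theorem on symmetries of Julia sets \cite{Le}.

\begin{theorem}\label{levin}
Let $\Omega$ be a domain whose complement has no isolated points, and let $\kappa$ be a contraction of $(D,z)$ with fixed point $p$. Assume that
\begin{itemize}
\item[(a)] $\Omega$ has no free arcs, or
\item[(b)] $p$ is surrounded by arbitrarily small Jordan curves lying in $\Omega$.
\end{itemize}
If symmetries $\sigma_k$ of $\Omega$ at $z$ converge to the identity locally uniformly on $D$, then $\sigma_k=\id$ for all large $k$.
\end{theorem}

\begin{proof}
Suppose, after passing to a subsequence, that $\sigma_k\ne\id$ for all $k$. In the Koenigs coordinate $w$, we have $\kappa(w)=\lambda w$, where $0<|\lambda|<1$, and we may assume that $D\supset\{|w|\le4\}$. Replacing $z$ by an iterate, we may also assume that $z$ and $\lambda z$ are joined in $\Omega\cap\{|w|<1\}$. Let $N\subset\Omega$ be a small disk about $z$.

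We claim that the maps $\lambda^{-n}\sigma_k(\lambda^nw)$ contain a sequence of the form
\begin{equation}\label{euler}
\tau_j(w)=w+\eps_j\bigl(cw^m+o(1)\bigr),\qquad \eps_j\downarrow0,\quad |c|=1,\quad m\ge0,
\end{equation}
uniformly for $|w|<3$. Set $e_k=\max_{|w|\le4}|\sigma_k(w)-w|$. Uniformly in $n$,
\[
\lambda^{-n}\sigma_k(\lambda^nw)-w=\lambda^{-n}\sigma_k(0)+O(e_k).
\]
If $\sigma_k(0)\ne0$ for infinitely many $k$, take the least $n$ with $|\lambda^{-n}\sigma_k(0)|\ge\sqrt{e_k}$. A subsequence then satisfies \eqref{euler} with $m=0$. Otherwise, let $a_kw^{m_k}$, $m_k\geq1$, be the lowest term of $\sigma_k(w)-w$. For fixed $k$,
\[
\lambda^{-n}\sigma_k(\lambda^nw)-w=a_k\lambda^{n(m_k-1)}\bigl(w^{m_k}+O(|\lambda|^n)\bigr).
\]
If $m_k\ge2$ for some $k$, fix this $k$ and let $n\to\infty$. If all $m_k$ equal $1$, then $a_k\to0$, and we take $n=n(k)$ sufficiently large. Passing to a subsequence proves the claim.

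For large $j$, the maps $\tau_j$ are symmetries at the points of $N$. Let $\xi_t$ be the real flow of $cw^m\partial_w$. Choose $t_0>0$ so that, for $|t|\le t_0$, the map $\xi_t$ sends $\{|w|\le2\}$ into $\{|w|<5/2\}$ and sends $z$ into $N$. By \eqref{euler}, the iterates $\tau_j^{\circ\lfloor t/\eps_j\rfloor}$ converge to $\xi_t$ on $\{|w|<2\}$, and they are symmetries at $z$. Let $G$ be the component of $\Omega\cap\{|w|<2\}$ containing $z$. By Hurwitz's theorem,
\begin{equation}\label{flow}
\xi_t(G)\subset\Omega,\qquad |t|\le t_0.
\end{equation}

Assume (a). Since $0$ is a non-isolated point of the complement of $\Omega$, there is $q\in\partial G$ with $0<|q|<2$. Take a small square about $q$ in a holomorphic coordinate in which $\xi_t$ is a horizontal translation. By \eqref{flow}, each horizontal segment of the square that meets $G$ lies in $G$. Thus, $G$ meets the square in a non-empty union of open horizontal strips, which omits $q$. One of these strips has a side inside the square. This side lies in $\partial\Omega$ and gives a free arc, a contradiction.

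Assume (b). Take a Jordan domain $D'$ with $0\in D'\Subset\{|w|<1\}$ and $\partial D'\subset\Omega$. The set $\Omega\cap\overline{D'}$ is connected and contains $\lambda^nz$ for large $n$, so it lies in $G$. By \eqref{flow}, the trajectory of any point of $D'\setminus\Omega$ stays in $D'\setminus\Omega$ for all real times. There is such a point other than $0$. A bounded complete trajectory of $cw^m\partial_w$ through a non-zero point either tends to $0$ or is a circle about $0$. In the first case, it crosses the small curves in (b). In the second, it separates $\Omega$. Both are impossible.
\end{proof}

\section{Infinitely connected components}

In this section, $V$ is an infinitely connected basin. Let $o$ be the limit of the iterates of $A$ on $V$, let $d=\deg A$, and fix $\ell$ with $2^\ell>4d$. Consider the finite set consisting of $o$ and the critical values of $A^{\circ\ell}$ and $X$. Some component of $\CP\setminus V$ misses this set and can be separated from it by a smooth Jordan curve in $V$. Hence, there are smooth Jordan domains $D\Subset D^+$, whose closures miss this finite set, such that
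\[
D\not\subset V,\qquad \overline{D^+}\setminus D\subset V.
\]
The sets $D\cap V$ and $D^+\cap V$ are connected. Fix $z\in D\cap V$.

\begin{lemma}\label{branch}
For every finite set $F$, there is an inverse branch $\theta\colon D^+\to D\setminus F$ of an iterate of $A$ such that $\theta(z)\in V$.
\end{lemma}

\begin{proof}
We count branches as in \cite{Ly}, \cite{FLM}. Let $N_n$ be the number of univalent inverse branches of $A^{\circ n}$ on $D^+$ that send $z$ into $V$. Their images are disjoint, so at most $2d-2$ of them contain a critical value of $A$. Since $A|_V$ has degree at least two,
\[
N_\ell\ge2^\ell,\qquad N_{n+1}\ge2(N_n-2d+2).
\]
Thus, $N_n\to\infty$.

Choose $k$ so that $A^{\circ k}(\partial D)$ lies in a closed Jordan disk $Q\subset V$. The set $A^{\circ k}(D\cap V)\setminus Q$ is open and closed in the connected set $V\setminus Q$, and it is non-empty because $D$ meets $\partial V$. Hence, it equals $V\setminus Q$.

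Take $n$ so large that $A^{\circ n}(Q)\cap D^+=\emptyset$ and that one of the $N_n$ branches, say $\theta_0$, has image disjoint from $A^{\circ k}(F)$ and from the critical values of $A^{\circ k}$. This image misses $Q$. Therefore, $\theta_0$ lifts under $A^{\circ k}$ to a branch $\theta$ with $\theta(z)\in D\cap V$, and $\theta(D^+)$ misses both $F$ and $\partial D$.
\end{proof}

\begin{theorem}\label{infinite}
If $V$ is infinitely connected, then the curve $(X,Y)(\CP)$ is weakly $(A,B)$-preperiodic.
\end{theorem}

\begin{proof}
Let $\kappa$ be a branch given by Lemma~\ref{branch}. It is a contraction of $(D,z)$, and its fixed point $p$ is surrounded by the curves $\kappa^{\circ n}(\partial D)\subset V$. Let $\chi$ be a branch of $X^{-1}$ on $D^+$ with $\chi(z)\in U$. The maps $Y\circ\chi\circ\kappa^{\circ n}$ are symmetries from $V$ to $W$. They send $D$ to open sets that meet $J(B)$ and have diameters tending to zero.

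Let $L$ be a spherical Lipschitz constant of $B$, and fix $\eps>0$ with $L\eps$ small. Let $b_n$ be the least integer for which
\[
H_n=B^{\circ b_n}\circ Y\circ\chi\circ\kappa^{\circ n}
\]
sends $D$ to a set of diameter at least $\eps$. Then $b_n\to\infty$, and this diameter is at most $L\eps$ for large $n$. Hence, the family $(H_n)$ is normal on $D$. It is also normal on $D^+\cap V$, where it takes values in $W$. Thus, a subsequence converges on $D^+$ to a map $H$. The convergence is uniform on $\overline D$, so $H$ is not constant. We renumber the subsequence and assume that $b_n$ is strictly increasing.

Apply Lemma~\ref{branch} to the set $F$ of critical points of $H$ in $\overline D$. Then $H$ is univalent near $\theta(p)$. Hence, for a fixed large $j$, the symmetries $G_n=H_n\circ\theta\circ\kappa^{\circ j}$ are univalent on $D^+$ for large $n$ and have a univalent limit. The maps $G_n^{-1}\circ G_{n+1}$ are then symmetries of $V$ at $z$ that converge to the identity on $D$. By Theorem~\ref{levin}(b), $G_n=G_{n+1}$ for large $n$, and so $H_n=H_{n+1}$.

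The graph of $H_n$ lies in the irreducible curve $(A^{\circ a_n}\circ X,B^{\circ b_n}\circ Y)(\CP)$, where $a_n$ is strictly increasing. Thus, two consecutive such curves coincide.
\end{proof}

\section{Distortion near the boundary}

In Sections~4--6, the domains $U,V,W$ are finitely connected. Each of them is conformally equivalent to a domain bounded by analytic Jordan curves, which we call its \emph{border}. In these models, the maps \eqref{four} extend by reflection and induce unramified coverings of the borders.

Let $\Omega$ be $U$ or $V$, and choose the coordinate so that $\infty\in\Omega$. A \emph{collar} is a bounded univalent map $\phi$ of one of the following two kinds:
\begin{itemize}
\item a conformal parametrization of a one-sided neighborhood of a border curve of $\Omega$ by $\{0<\Im y<h\}/\Z$, with $\R/\Z$ corresponding to that curve;
\item the restriction to $\{0<\Im y<h\}$ of a conformal map of the upper half-plane onto $\Omega$.
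\end{itemize}
We use $\phi$ only where $\Im y$ is smaller than a constant, which we are free to decrease. The word ``hyperbolic'' refers to the metric $|dy|/\Im y$. We denote by $m$ the measure with density $1/\Im y$ with respect to Euclidean area. Set
\[
\delta(y)=|\phi'(y)|\Im y,\qquad D(y,M)=\{w:|w-\phi(y)|<M\delta(y)\}.
\]
Koebe's theorem, applied to $\phi$ and $\phi^{-1}$, gives
\[
\delta(y)/4\le\dist(\phi(y),\partial\Omega)\le4\delta(y).
\]
In particular, $\delta(y)\to0$ uniformly as $\Im y\to0$. For $q\in\partial\Omega$, set
\[
\Phi_q(y)=\frac{\delta(y)}{|\phi(y)-q|}\le4.
\]
This is the hyperbolic norm of the differential of $\log(\phi-q)$. Both $\delta$ and $\Phi_q$ change by a bounded factor along paths of bounded hyperbolic length, uniformly in $q$.

The first estimate is a length--area inequality.

\begin{lemma}\label{area}
Assume that all points of a set $\Theta$ can be joined to one point by paths in the collar of hyperbolic length at most $T$, where $T\ge1$. Then, with constants independent of $q\in\partial\Omega$:
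\begin{itemize}
\item[(a)] if $\Theta$ is measurable, then $\int_\Theta\Phi_q\,dm\le C(T\area\Theta)^{1/2}$;
\item[(b)] if $\Theta$ consists of $N$ points at mutual hyperbolic distances at least $c>0$, then the mean of $\Phi_q$ over $\Theta$ is at most $C(c)(T/N)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\log|w-q|$ varies by at most $8T$ on $\phi(\Theta)$. Since $\phi$ is injective,
\[
\int_\Theta\frac{\Phi_q(y)^2}{(\Im y)^2}\,d\area=\int_{\phi(\Theta)}\frac{d\area}{|w-q|^2}\le16\pi T.
\]
The Cauchy--Schwarz inequality gives (a). For (b), apply the same estimate to a union of disjoint hyperbolic disks of a fixed small radius centered at the points of $\Theta$. This bounds $\sum_\Theta\Phi_q^2$ by a multiple of $T$, and we use the Cauchy--Schwarz inequality again.
\end{proof}

Let $\gamma$ be a locally univalent map between open subsets of the domain of $\phi$. We call $\gamma$ \emph{admissible} if $\phi\circ\gamma\circ\phi^{-1}$ is given, near every point, by one and the same word in the maps \eqref{four} and their local inverses. The second estimate is of Denjoy--Schwartz type.

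\begin{lemma}\label{chain}
Let $\Gamma$ be a finite set of admissible maps. There is a finite set $E\subset\partial\Omega$ such that the function $\Phi=\sum_{q\in E}\Phi_q$ has the following property. For all $M,\Lambda\ge1$, there is $\eps=\eps(M,\Lambda)>0$ such that, whenever
\[
y_{j+1}=\gamma_j(y_j),\quad\gamma_j\in\Gamma\quad(0\le j<n),\qquad\sum_{j<n}\Phi(y_j)\le\eps,
\]
and the hyperbolic derivatives of all the maps $\gamma_{j-1}\circ\dots\circ\gamma_0$ at $y_0$ are at most $\Lambda$, the germ
\[
F=\phi\circ\gamma_{n-1}\circ\dots\circ\gamma_0\circ\phi^{-1}
\]
extends to $D(y_0,M)$ as a univalent symmetry of $\Omega$ at $\phi(y_0)$, and $|F'|\le2|F'(\phi(y_0))|$ on this disk.
\end{lemma}

\begin{proof}
Consider the algebraic functions defined by the words for the maps in $\Gamma$ and by their right subwords. Let $E_0\subset\C$ be a finite set that meets $\partial\Omega$ and contains the finite branch points, poles, and critical points of all their branches. Each germ $s=\phi\circ\gamma\circ\phi^{-1}$, $\gamma\in\Gamma$, continues as a symmetry to the largest disk about its base point that misses $E_0$. The Puiseux expansions show that $|s''/s'|\le C/\dist(\cdot,E_0)$ there. Set $E=E_0\cap\partial\Omega$. When $\Im y$ is small,
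\[
\delta(y)/\dist(\phi(y),E_0)\le C\Phi(y).
\]

Let $F_j$ be the germ corresponding to the first $j$ maps, and let $w_j=\phi(y_j)$. We show by induction that $F_j$ extends to $D(y_0,M)$ as a symmetry and satisfies
\begin{equation}\label{dist}
\bigl|\log\bigl(F_j'/F_j'(w_0)\bigr)\bigr|\le C'M\Lambda\sum_{i<j}\Phi(y_i)\le1/2.
\end{equation}
We have $\delta(y_0)|F_j'(w_0)|\le\Lambda\delta(y_j)$, so \eqref{dist} implies that $F_j$ maps $D(y_0,M)$ into $D(y_j,2M\Lambda)$. If $\eps$ is small, the radius of this disk is at most $\dist(w_j,E_0)/2$. Hence, the next germ $s$ extends to it, and $\log s'$ varies on it by at most $C'M\Lambda\Phi(y_j)$. This gives \eqref{dist} for $j+1$. Finally, \eqref{dist} implies that $F'/F'(w_0)$ has positive real part on a disk, so $F$ is univalent.
\end{proof}

\section{Simply connected basins}

Let $\Omega=V$ be a simply connected basin. In the attracting case, we use the collar $\phi(y)=\psi(e^{2\pi iy})$, write $P$ in the coordinate $y$, and represent points modulo $\Z$ by $|\Re y|\le1/2$. In the parabolic case, we use the half-plane coordinate of \eqref{boole}. In both cases,
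\begin{equation}\label{mass}
\sum_{P(x)=y}\Im x=\Im y.
\end{equation}
In the first case, this says that the product of the moduli of the preimages of a point under a Blaschke product fixing $0$ is the modulus of that point. In the second, it follows from Vieta's formula.

Furthermore, $\Im P(y)\ge\Im y$, and on every bounded set we have $\Im P(y)\ge\vartheta\Im y$ for some $\vartheta>1$. This follows from the Schwarz--Pick lemma applied to $P(z)/z$ in the first case, and directly from \eqref{boole} in the second. In particular, the critical values of the iterates of $P$ in the upper half-plane all lie above some positive height.

For a compact interval $I\subset\R$, set $Q_t=I+i[t,2t]$. The measure $m(Q_t)=|I|\log2$ does not depend on $t$.

\begin{lemma}\label{visits}
For all small $t$ and every measurable function $\Psi\ge0$ vanishing above a fixed sufficiently small height,
\[
\int_{Q_t}\sum_{j\ge0}\Psi\circ P^{\circ j}\,dm\le C_I\int\Psi\,dm.
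\]
\end{lemma}

\begin{proof}
Let $\Psi(y)\neq0$ and $P^{\circ j}(x)=y$. The inverse branch sending $y$ to $x$ maps the disk of radius $\Im y$ about $y$ into the upper half-plane. By the Schwarz lemma, $|(P^{\circ j})'(x)|^{-1}\le2\Im x/\Im y$. Changing variables, we bound the left-hand side by
\[
4\int\frac{\Psi(y)}{\Im y}\Bigl(\sum_{j\ge0}\ \sum_{x\in Q_t,\ P^{\circ j}(x)=y}\Im x\Bigr)dm(y).
\]
An orbit visits $Q_t$ at most $N$ times, where $\vartheta^N>2$. Sort the points $x$ in the inner sums by the number of visits to $Q_t$ on the way from $x$ to $y$. There are at most $N$ classes, and no point is an iterate of another point of the same class. By \eqref{mass}, each class contributes at most $\Im y$.
\end{proof}

\begin{lemma}\label{tail}
There is $M_0\ge3$ with the following property. For small $t$, and for all $x\in I$ outside a set of length at most $|I|/4$, the curve $\phi(x+i(0,2t])$ lies in $D(y,M_0)$ for every $y\in x+i[t,2t]$.
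\end{lemma}

\begin{proof}
Divide $I$ into intervals $I'$ with lengths between $t/2$ and $t$. For each of them, choose a point of $\phi(I'+2it)$, and let $q$ be a nearest point of $\partial V$. Set
\[
l(x)=\int_0^{2t}\Phi_q(x+i\tau)\,\frac{d\tau}{\tau}.
\]
Applying Lemma~\ref{area}(a) to the rectangles $I'+i[2^{-k}t,2^{1-k}t]$, we get
\[
\int_{I'}l(x)\,dx\le C\sum_{k\ge0}\bigl((k+1)2^{-k}t|I'|\bigr)^{1/2}\le C_1|I'|.
\]
Thus, $l(x)\le4C_1$ on three quarters of $I'$. For such $x$, the curve in question stays within distance $e^{4C_1}|\phi(x+2it)-q|$ of $q$, and this distance is at most a fixed multiple of $\delta(y)$.
\end{proof}

\begin{theorem}\label{basin}
Assume that $V$ has no free arcs. Let $\gamma$ be univalent near a point of $\R$, real and increasing on $\R$, and admissible above $\R$. Then the Zariski closure $Z$ of the graph of $s=\phi\circ\gamma\circ\phi^{-1}$ is weakly $(A,A)$-preperiodic.
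\end{theorem}

\begin{proof}
Let $I$ be a compact interval in the domain of $\gamma$. By the Schwarz--Pick lemma, the hyperbolic derivatives of $P^{\circ j}$ and $P^{\circ j}\circ\gamma$ are at most $4$ as long as the orbit stays at small height. Set $M=4M_0$, and let $\Phi$ and $\eps=\eps(M,4)$ be given by Lemma~\ref{chain} for $\Gamma=\{P,\gamma\}$.

\smallskip
\emph{Step 1: a region that orbits leave through a compact set.} For small $\eta>0$, set
\begin{align*}
\Pi&=\{0<\Im y<\eta,\ (\Re y)^4\Im y\le1\},\\
K&=\{\eta\le\Im y\le\eta^{1/2},\ (\Re y)^4\Im y\le1\}.
\end{align*}
In the parabolic case, let $\Pi'$ consist of the points $y\in\Pi$ with $\min_i|y-x_i|\le(\Im y)^{1/7}$. In the attracting case, let $\Pi'=\emptyset$. We claim that
\begin{equation}\label{trap}
P(\Pi\setminus\Pi')\subset\Pi\cup K.
\end{equation}
This is clear in the attracting case. In the parabolic case, put $x=\Re y$ and $c=\sum c_i$. For large $|x|$ and $\Im y\le1$,
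\[
\frac{\Im P(y)}{\Im y}=1+\frac c{x^2}+O(|x|^{-3}),\qquad
\frac{\Re P(y)}{x}=1-\frac c{x^2}+O(|x|^{-3}).
\]
Thus, for $|x|$ larger than some $R_0$, the map $P$ decreases $(\Re y)^4\Im y$ and at most doubles $\Im y$. For $|x|\le R_0$ and $y\in\Pi\setminus\Pi'$, we have $|\Re P(y)|\le C(\Im y)^{-1/7}$ and $\Im P(y)\le C(\Im y)^{5/7}$. This proves \eqref{trap}.

No orbit stays in $\Pi$ forever. Indeed, its imaginary parts are bounded below, so it would be bounded, whereas all orbits tend to infinity.

\smallskip
\emph{Step 2: most points admit univalent magnifications.} Set
\[
\Psi=\mathbf 1_{\Pi'}+\eps^{-1}\Phi\,\mathbf 1_\Pi.
\]
We have $m(\Pi')=O(\eta^{1/7})$. The part of $\Pi$ between heights $\tau$ and $2\tau$ has area $O(\tau^{3/4})$, and Lemma~\ref{area}(a) applies to it with $T=O(\tau^{-1/4})$. The integral of $\Phi\,dm$ over this part is therefore $O(\tau^{1/4})$. Summing over dyadic $\tau$, we see that $\int\Psi\,dm\to0$ as $\eta\to0$.

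The set $\gamma(Q_t)$ is covered by a bounded number of rectangles of the same kind as $Q_t$ over a fixed interval, and $\gamma$ distorts $m$ by a bounded factor. By Lemma~\ref{visits}, we can fix $\eta$ so that, for all small $t$, the inequality
\begin{equation}\label{good}
\sum_{j\ge0}\Psi(P^{\circ j}(y))+\sum_{j\ge0}\Psi(P^{\circ j}(\gamma(y)))<1
\end{equation}
holds on $Q_t$ outside a set of measure at most $m(Q_t)/4$.

Consequently, for each small $t$, there is a set of length at least $|I|/2$ of points $x\in I$ that satisfy the conclusion of Lemma~\ref{tail} and lie below a point of $Q_t$ satisfying \eqref{good}. Some $x$ belongs to these sets for a sequence $t\to0$. We obtain points $y_k$ with $\Re y_k=x$ and $\Im y_k\downarrow0$ that satisfy \eqref{good}, and such that $\phi$ maps the vertical segment below $y_k$ into $D(y_k,M_0)$.

For large $k$, the points $y_k$ and $\gamma(y_k)$ lie in $\Pi$. By \eqref{good}, their orbits avoid $\Pi'$. By Step~1, these orbits stay in $\Pi$ until they enter $K$, say at times $a_k$ and $b_k$. Clearly, $a_k,b_k\to\infty$. By \eqref{good} and Lemma~\ref{chain}, both $A^{\circ a_k}$ and $A^{\circ b_k}\circ s$ are univalent symmetries of $V$ on $D(y_k,M)$.

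\smallskip
\emph{Step 3: two magnifications coincide.} Put $L_k(\zeta)=\phi(y_k)+\delta(y_k)\zeta$ and
\[
f_k=A^{\circ a_k}\circ L_k,\qquad g_k=A^{\circ b_k}\circ s\circ L_k,\qquad|\zeta|<M.
\]
We have $f_k(0)\in\phi(K)$ and $|f_k'(0)|\le4\max_K\delta$. Since $D(y_k,5)\not\subset V$, the image of $\{|\zeta|<5\}$ under $f_k$ is not contained in $V$. Hence, $10|f_k'(0)|\ge\dist(\phi(K),\partial V)$. The same bounds hold for $g_k$.

Passing to a subsequence, we may assume that $f_k$ and $g_k$ have univalent limits, that $a_k$ and $b_k$ are strictly increasing, and that all the maps $f_k^{-1}\circ f_l$ and $g_k^{-1}\circ g_l$ are defined and within $1/20$ of the identity for $|\zeta|\le3M/4$. Since $D(y_k,1/4)\subset V$, the maps
\[
F_{k,l}=L_k\circ f_k^{-1}\circ f_l\circ L_l^{-1},\qquad G_{k,l}=L_k\circ g_k^{-1}\circ g_l\circ L_l^{-1}
\]
are symmetries of $V$ at all points of $D(y_l,1/5)$.

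Let $D=D(y_1,M/2)$ and $z=\phi(y_1)$. For large $k$, we have $F_{k,1}(D)\subset D(y_k,M)\Subset D$. The point $F_{k,1}(z)$ lies in $D(y_k,1/4)$, and $\phi(y_k)$ is joined to $z$ in $D\cap V$ by the image of a vertical segment. Thus, $F_{k,1}$ is a contraction of $(D,z)$.

The symmetries $F_{1,k}\circ G_{k,k+1}\circ F_{k+1,1}$ converge to the identity on $D$. By Theorem~\ref{levin}(a), they equal the identity for large $k$. This means that
\[
g_k\circ f_k^{-1}=g_{k+1}\circ f_{k+1}^{-1}
\]
on an open set. Since the graph of $g_k\circ f_k^{-1}$ lies in the irreducible curve $(A^{\circ a_k},A^{\circ b_k})(Z)$, the theorem follows.
\end{proof}

\section{Rotation domains}

If $V$ and $W$ are both rotation domains, neither function expands the border. We show that if the two rotations did not commute, they would together generate both a contraction and non-trivial symmetries arbitrarily close to the identity. The latter come from iterated commutators, a device going back to Zassenhaus and used for analytic diffeomorphisms by Ghys \cite{Gh}. What matters here is that the commutators approach the identity much faster than their lengths grow.

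\begin{theorem}\label{rot}
Assume that $\Omega=U$ has no free arcs, and let $\phi$ be a collar of a border curve. Let $\alpha(y)=y+\theta$ with $\theta$ irrational, and let $\beta$ be an orientation-preserving analytic diffeomorphism of $\R/\Z$. If $\alpha$ and $\beta$ are admissible above $\R/\Z$, then $\beta$ is a rotation.
\end{theorem}

\begin{proof}
Suppose that $\beta$ is not a rotation.

\smallskip
\emph{Step 1: a binary tree.} There is a real point $x_0$ with $\beta'(x_0)<1$. Take a small disk $\Delta$ about $x_0$ such that $\beta$ is univalent, with $\sup|\beta'|<1$, on the concentric disk $2\Delta$. For infinitely many $j$, the map $\alpha^{\circ j}\circ\beta$ sends each of $\Delta$ and $2\Delta$ compactly into itself. Two such maps have different fixed points. Taking high iterates of them, we obtain admissible maps $\gamma_1,\gamma_2$ for which $\gamma_1(\overline\Delta)$ and $\gamma_2(\overline\Delta)$ are disjoint. Let $\Phi$ be given by Lemma~\ref{chain} for $\Gamma=\{\alpha^{\pm1},\beta^{\pm1},\gamma_1,\gamma_2\}$.

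Fix $y_\emptyset\in\Delta$ with small positive imaginary part. For a word $v=v_1\dots v_n$ in the letters $1,2$, set
\[
\gamma_v=\gamma_{v_1}\circ\dots\circ\gamma_{v_n},\qquad y_v=\gamma_v(y_\emptyset).
\]
By Koebe's theorem, the maps $\gamma_v/\gamma_v'(x_0)$ are uniformly bi-Lipschitz on $\Delta$. They also commute with complex conjugation. This has the following consequences.
\begin{itemize}
\item The hyperbolic derivatives of all $\gamma_v$ lie in a fixed interval $[1/\Lambda,\Lambda]$.
\item The point $y_v$ is joined to $y_{v1}$ and $y_{v2}$ by paths of bounded hyperbolic length.
\item Distinct words of the same length give points at hyperbolic distance bounded below. Indeed, if $u$ is their longest common prefix, then their Euclidean distance is at least a fixed multiple of $\gamma_u'(x_0)$, and their heights are at most a fixed multiple of it.
\item The heights $\Im y_v$ tend to zero as $|v|\to\infty$, and $\Im y_v\ge c\lambda^{|v|}$ for some $c,\lambda>0$.
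\end{itemize}
By Lemma~\ref{area}(b), for all words $u,u'$, all $n\ge0$, and all $q\in\partial U$,
\begin{equation}\label{mean}
2^{-n}\sum_{|v|=n}\Phi_q(y_{uvu'})\le C(n+|u'|+1)^{1/2}\,2^{-n/2}.
\end{equation}

\smallskip
\emph{Step 2: a contraction.} Let $u$ be any word, and let $q$ be a point of $\partial U$ nearest to $\phi(y_u)$. Consider the sum of $\Phi_q(y_\omega)$ over the \emph{prefixes} $\omega$ of $uvu$ of length at least $|u|$. By \eqref{mean}, its mean over $|v|=n$ is at most $C_0+o(1)$ as $n\to\infty$, where $C_0$ does not depend on $u$. Hence, for large $n$, this sum is at most $4(C_0+1)$ for at least three quarters of the words $v$. For these $v$, the function $\log|\phi-q|$ varies by a bounded amount along the path through the points $y_\omega$. Therefore,
\begin{equation}\label{join}
\phi(y_u)\text{ and }\phi(y_{uvu})\text{ are joined in }U\cap D(y_u,M_0),
\end{equation}
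where $M_0\ge3$ does not depend on $u$ or $n$.

Set $M=4M_0$ and $\eps=\eps(M,\Lambda)$. We now fix $u$ so that
\begin{equation}\label{root}
\sum_{n\ge0}2^{-n}\sum_{|v|=n}\Phi(y_{vu})<\eps/8.
\end{equation}
This is possible because, by \eqref{mean}, the mean of the left-hand side over all $u$ of length $r$ is at most $C\sum_{n\ge r}(n+1)^{1/2}2^{-n/2}$.

By \eqref{root} and \eqref{mean}, the sum of $\Phi(y_\omega)$ over the \emph{suffixes} $\omega$ of $uvu$ of length at least $|u|$ has mean at most $\eps/8+o(1)$. Thus, for every large $n$, there is a word $v$ for which this sum is at most $\eps$ and \eqref{join} holds. By Lemma~\ref{chain}, the germ $\phi\circ\gamma_{uv}\circ\phi^{-1}$ extends to a univalent symmetry that maps $D(y_u,M)$ into $D(y_{uvu},2M\Lambda)$. The radius of the latter disk tends to zero as $n\to\infty$. In view of \eqref{join}, we obtain a contraction of $(D,z)$, where $D=D(y_u,M/2)$ and $z=\phi(y_u)$.

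\smallskip
\emph{Step 3: short words close to the identity.} Fix $k$ with $2^{-k/4}<\lambda$. For large $n$, put $N=\lceil2^{n/4}\rceil$. By Dirichlet's theorem, there is $j$ with $1\le j\le N$ such that $\rho=\alpha^{\circ j}$ is the rotation by an irrational number $t$ with $|t|\le1/N$. Define
\[
\beta_0=\beta,\qquad\beta_{i+1}=\rho\circ\beta_i\circ\rho^{-1}\circ\beta_i^{-1}.
\]
None of the $\beta_i$ is a rotation. Indeed, if $\beta_{i+1}$ is a rotation, then so is $\beta_i\circ\rho^{-1}\circ\beta_i^{-1}$, and comparing rotation numbers shows that it equals $\rho^{-1}$. Thus, $\beta_i$ commutes with an irrational rotation and is itself a rotation. Descending to $i=0$ gives a contradiction.

Writing a lift of $\beta_i$ as $\id+e_i$, we have
\[
e_{i+1}(y)=e_i(\beta_i^{-1}(y)-t)-e_i(\beta_i^{-1}(y)).
\]
Applying Cauchy's estimate $k$ times, we get
\begin{equation}\label{close}
\beta_k(y)-y=O(N^{-k})=o(\lambda^n)
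\end{equation}
on a neighborhood of $\R/\Z$ independent of $n$.

The map $\beta_k$ is a word with $O(N)$ letters $\alpha^{\pm1}$ and only $2^k$ letters $\beta^{\pm1}$. Hence, its right subwords $\pi$ are hyperbolically bi-Lipschitz near $\R/\Z$, uniformly in $n$. For each $\pi$, Lemma~\ref{area}(b) applies to the points $\pi(y_{vu})$, $|v|=n$, with $T=O(n)$. Thus,
\[
2^{-n}\sum_{|v|=n}\sum_\pi\Phi(\pi(y_{vu}))=O(Nn^{1/2}2^{-n/2})=o(1).
\]
Together with \eqref{root}, this allows us to choose, for each large $n$, a word $v$ of length $n$ with two properties:
\begin{itemize}
\item the sum of $\Phi(y_\omega)$ over the suffixes $\omega$ of $vu$ of length at least $|u|$ is at most $\eps$;
\item the sum $\sum_\pi\Phi(\pi(y_{vu}))$ tends to zero as $n\to\infty$.
\end{itemize}

\smallskip
\emph{Step 4: the contradiction.} By Lemma~\ref{chain}, $F_n=\phi\circ\gamma_v\circ\phi^{-1}$ is a univalent symmetry on $D(y_u,M)$. By the same lemma, for every fixed $M'$ and all large $n$, the germ $s_n=\phi\circ\beta_k\circ\phi^{-1}$ is a univalent symmetry on $D(y_{vu},M')$.

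Use the coordinate $\zeta=(w-\phi(y_{vu}))/\delta(y_{vu})$. By \eqref{close}, $\beta_k$ moves points by $o(\Im y_{vu})$, so $s_n$ tends to the identity near $\zeta=0$. By the derivative bound in Lemma~\ref{chain} and Vitali's theorem, it does so locally uniformly in the $\zeta$-plane. The univalent maps $\zeta\circ F_n$ vanish at $z$, and their derivatives at $z$ are bounded above and below. It follows that the maps
\[
F_n^{-1}\circ s_n\circ F_n
\]
are defined on $D$ for large $n$, are symmetries of $U$ at $z$, and converge to the identity. None of them is the identity, since $\beta_k\ne\id$. Together with Step~2, this contradicts Theorem~\ref{levin}(a).
\end{proof}

\section{Proofs of Theorems \ref{t1}, \ref{t2}, and \ref{t3}}

\begin{proof}[Proof of Theorem~\ref{t3}]
We keep the assumptions of Section~\ref{s21}. If $U$ is infinitely connected, then \eqref{main} follows from Theorem~\ref{infinite} and Lemma~\ref{curve}. If $U$ is finitely connected and has a free arc, then Lemma~\ref{free}, applied to $V$ and to $W$, gives the first alternative of the theorem. Assume therefore that $U,V,W$ are finitely connected and have no free arcs.

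Suppose first that one of $V,W$ is a basin. By symmetry, we may assume that it is $V$. Choose points $\xi,\xi'$ on the border of $U$ with $Y(\xi')=B(Y(\xi))$. In the parabolic case, we move them slightly so that neither $X(\xi)$ nor $X(\xi')$ is the point $y=\infty$. Let $\sigma$ be the branch of $Y^{-1}\circ B\circ Y$ sending $\xi$ to $\xi'$. In the coordinate $y$, the branch of $X\circ\sigma\circ X^{-1}$ sending $X(\xi)$ to $X(\xi')$ is a map $\gamma$ as in Theorem~\ref{basin}. That theorem and Lemma~\ref{crit} give \eqref{main}.

Suppose now that $V$ and $W$ are rotation domains. Fix a border curve of $U$. It covers a border curve of $V$ under $X$, with some degree $e$. The latter curve has a collar $\phi_V$ with $A\circ\phi_V(y)=\phi_V(y+\theta)$, where $\theta$ is irrational. Lift it to a collar $\phi$ of $U$ with $X\circ\phi(y)=\phi_V(ey)$. Then $\alpha(y)=y+\theta/e$ satisfies
\[
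X\circ\phi\circ\alpha=A\circ X\circ\phi.
\]
The same construction for $Y$ and $B$, followed by an analytic change of the border coordinate, gives an orientation-preserving analytic diffeomorphism $\beta$ of $\R/\Z$ with
\[
Y\circ\phi\circ\beta=B\circ Y\circ\phi.
\]
Both maps are admissible. By Theorem~\ref{rot}, $\beta$ is a rotation, so it commutes with $\alpha$. Hence, $(A,A)$ sends the point $(X\circ\phi(y),X\circ\phi\circ\beta(y))$ to the point of the same form with parameter $\alpha(y)$. The irreducible curve containing these points is thus $(A,A)$-invariant. Lemma~\ref{crit}, with $\sigma=\phi\circ\beta\circ\phi^{-1}$, gives \eqref{main}.

The last assertion of the theorem follows from \eqref{main} by taking supports.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Apply Theorem~\ref{t3} with $X=Y=\id$. In the second alternative, $\mu_A=\mu_B$ and $J(A)=J(B)$. In the first, each of the two Julia sets is the boundary of every component of its complement, so both are equal to the boundary of the common component.
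\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Passing to iterates, we may assume that $U=V=W$ is invariant and $X=Y=\id$. By Lemma~\ref{free}, $U$ has no free arcs. The proof of Theorem~\ref{t3} shows that $\alpha$ and $\beta$ commute, and hence so do $A$ and $B$. By Ritt's theorem \cite{Ri}, two commuting rational functions of degree at least two have a common iterate unless they are Latt\`es maps or are conjugate to maps of the form $z^{\pm d}$ or $\pm T_d$. None of these has a rotation domain.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c1}]
Since $B$ is a non-special polynomial, $J(B)$ is neither a circle nor an arc of a circle.

In case (a), Theorem~\ref{t1} gives $J(A)=J(B)$. By \cite{SS}, there is a polynomial $Q$ with this Julia set such that every polynomial with this Julia set is an iterate of $Q$ followed by an affine symmetry of $J(Q)$.

In case (b), Theorem~\ref{t3} with $Y=\id$ gives $X^{-1}(J(A))=J(B)$. It remains to apply Pakovich's criterion (\cite{P2}, see also \cite[Theorem~3.4]{P3}): if $X^{-1}(K)=J(B)$ for a compact set $K\subset\C$, then $\widehat A\circ X=X\circ B$ for a polynomial $\widehat A$ with $J(\widehat A)=K$.
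\end{proof}

\end{document}
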